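\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,indentfirst}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Existence of blowup solutions to viscous Boussinesq equations on $\R^3$ driven by a smooth heat source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
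The three-dimensional Boussinesq system with viscosity and thermal diffusion is the basic model of convection. Recently, OpenAI constructed a blowup solution of the Navier--Stokes equations with a smooth mechanical force. Starting from that solution, we prove that a buoyant fluid needs no mechanical force. A smooth, compactly supported heat source drives a fluid at rest to unbounded velocity in finite time, while the temperature stays smooth up to the blowup time. The same can be done at any interior point of any smooth Boussinesq flow. In particular, Navier--Stokes blowup occurs with a smooth force of one fixed direction. The main difficulty is that buoyancy acts only vertically. We show that the horizontal force exerted by any smooth, compactly supported stress can be removed exactly by a smooth, compactly supported change of the velocity and the pressure, and that this change can be made to vanish to infinite order at the singular point.
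\end{abstract}

\tableofcontents

\section{Introduction}
We study the formation of singularities in a three-dimensional incompressible fluid which is set in motion by differences of temperature. In the Boussinesq approximation the equations are
\begin{equation}\label{eq}
\begin{cases}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=\theta e_3,\\
\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta=Q,\\
\dv u=0,
\end{cases}
\end{equation}
with initial data $(u_0,\theta_0)$. Here $u$ is the velocity, $p$ the pressure and $\theta$ the temperature. The constants $\nu,\kappa\ge0$ are the viscosity and the thermal diffusivity, and $Q(x,t)$ is a prescribed heat source. The momentum equation contains no external force.

If $\theta_0$ and $Q$ vanish, then \eqref{eq} is the unforced Navier--Stokes system, or the Euler system when $\nu=0$. In two dimensions either kind of dissipation gives global regularity \cite{Chae}. In three dimensions, for $\nu=0$ and $\kappa>0$, Hmidi and Rousset \cite{HR} proved global regularity for sufficiently smooth axisymmetric data without swirl.

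For the Euler equations, Elgindi \cite{Elgindi} constructed blowup with $C^{1,\alpha}$ velocity and small $\alpha$, and finite energy was obtained in \cite{EGM}. The range $\alpha<1/3$ was reached in \cite{Shkoller,Chen,SWZZ}. Gao, Zhang and Zhang \cite{GZZ} carried the solution of \cite{EGM} over to \eqref{eq} with $\nu=0$, $\kappa=1$ and $Q=0$. In their solution the velocity is only $C^{1,\alpha}$, and the temperature is a small perturbation of a flow which would blow up without it.

Smooth data have been treated very recently. Following the program of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}, Alp\"oge and Buckmaster \cite{AB} proved blowup for the planar Boussinesq system with $\nu=\kappa=0$ and smooth forces in both equations. OpenAI constructed blowup for the unforced Euler equations \cite{OE}, and for the Navier--Stokes equations with a smooth force \cite{ON}; see also \cite{Zheng,LR}. Cao, Chi and Nie \cite{CCN} inserted the latter singularity into an arbitrary smooth flow by changing the force.

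The solution of \cite{ON} gives a Boussinesq singularity with $\theta=0$, provided a mechanical force is added to \eqref{eq}. This does not tell us whether heat can produce a singularity. Buoyancy has a fixed direction, and its strength obeys a transport--diffusion equation along the singular flow. To our knowledge, no blowup of a smooth solution of \eqref{eq} with $\nu>0$ was known.

\subsection{Main result}
We prove that heating alone produces blowup, in the presence of both dissipations.

\begin{theorem}\label{main}
Let $\nu>0$, $\kappa\ge0$, $T>0$, and let $B\subset\R^3$ be an open ball. There exists $Q\in C_c^\infty(B\times(0,\infty))$ such that \eqref{eq} with $u_0=0$, $\theta_0=0$ has a smooth solution $(u,p,\theta)$ on $\R^3\times[0,T)$, supported in a fixed compact subset of $B$, which satisfies
$$\limsup_{t\to T}\|u(t)\|_{L^\infty}=+\infty,$$
$$u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1),\qquad \theta\in C^\infty(\R^3\times[0,T]).$$
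This solution is unique in $C([0,T);H^3)$, so there is no global solution in that class.
\end{theorem}

The construction is local, and the fluid need not be at rest.

\begin{theorem}\label{general}
Let $\nu>0$, $\kappa\ge0$, and let $(\bar u,\bar p,\bar\theta)$ be a smooth solution of \eqref{eq} with source $\bar Q$ on $\Omega\times(0,T]$, where $\Omega\subset\R^3$ is open. Let $B_r(x_0)\subset\Omega$ and $0<r<T$. There exist $Q\in C_c^\infty(B_r(x_0)\times(T-r,T+r))$ and a solution $(u,p,\theta)$ of \eqref{eq} with source $\bar Q+Q$ such that:
\begin{enumerate}
\item $(u,p,\theta)=(\bar u,\bar p,\bar\theta)$ outside a compact subset of $B_r(x_0)\times(T-r,T]$;
\item $u,p$ are smooth on $\Omega\times(0,T]$ minus the point $(x_0,T)$, and $\theta$ is smooth on all of $\Omega\times(0,T]$;
\item $u$ is unbounded in every neighborhood of $(x_0,T)$.
\end{enumerate}
\end{theorem}

The initial and boundary values are not changed. Thus Theorem \ref{general} applies on the torus, in a container with no-slip walls, and to Rayleigh--B\'enard convection. Regarding $\theta e_3$ as a given force, we also strengthen the main theorem of \cite{ON}.

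\begin{cor}\label{onedir}
For every $\nu>0$ and every unit vector $e$ there is a scalar $g\in C_c^\infty(\R^3\times(0,\infty))$ such that the Navier--Stokes solution with force $g\,e$ and zero initial velocity becomes unbounded in finite time.
\end{cor}

For the inviscid system of \cite{GZZ}, the heating can be stopped before the singularity forms.

\begin{theorem}\label{inviscid}
Let $\nu=0$ and $\kappa\ge0$. There exist $0<t_1<T_*<\infty$ and $Q\in C_c^\infty(\R^3\times(0,t_1))$ such that the solution of \eqref{eq} with $u_0=0$, $\theta_0=0$ belongs to $C([0,T_*);H^m)$ for all $m$, and $\int_0^{T_*}\|\curl u\|_{L^\infty}dt=\infty$.
\end{theorem}

\begin{rem}
In Theorems \ref{main} and \ref{inviscid} all the kinetic energy is supplied by the work $\int\theta u_3$ of buoyancy. The source is essential to our argument, and we do not settle the viscous problem with $Q=0$.
\end{rem}

\begin{rem}
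The singular profiles are taken from \cite{ON,OE}. We state what we use in Theorems \ref{quotedNS} and \ref{quotedE}, and we do not reprove it. The new ingredients, Theorems \ref{removal} and \ref{transfer}, are proved in full and do not depend on those papers.
\end{rem}

We now describe the method. Suppose that the two horizontal momentum equations hold. Then the third one can be read as the definition of $\theta$, and the temperature equation as the definition of $Q$. So we must remove the horizontal force from the solution of \cite{ON}, exactly, and by a correction so small at the singular point that $Q$ is smooth.

The horizontal part of the divergence-free field
$$(\partial_1\partial_3\phi,\ \partial_2\partial_3\phi,\ -\partial_1^2\phi-\partial_2^2\phi)$$
is a horizontal gradient. Its time derivative is therefore absorbed by pressure and buoyancy, however fast $\phi$ oscillates in time. We use the Reynolds stress of such waves to cancel the force. We take the time frequency so large that the remaining oscillatory errors, including the viscous one, can be integrated away in time. Successive corrections use rationally independent frequencies of the \emph{same} size. Hence the error can be reduced by any power of the frequency without raising the frequency, and an iteration with smoothing converges in $C^\infty$.

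Several ideas come from earlier work. Cancelling an error by the mean square of oscillations is due to Nash \cite{Nash1}, and for fluids to De Lellis and Sz\'ekelyhidi \cite{DS}. Iteration with smoothing is from \cite{Nash2}, and repeated correction at a fixed frequency appears in K\"all\'en \cite{Kallen}. The closest results on the reach of a one-directional force belong to control theory. Coron and Lissy \cite{CL} proved local null controllability of the three-dimensional Navier--Stokes system with a one-component force, using Gromov's algebraic solvability. Nersesyan and Rissel \cite{NR} proved global approximate controllability of planar Boussinesq flows through the temperature. These results concern the state at a final time. Here a forced trajectory has to be followed up to its singular time.

\section{Preliminaries}
In this section we fix the notation, state the quoted results, and reduce the problem to the removal of a stress.

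\subsection{Notations}
We work on $\HH=\R^3\times(-\infty,T]$, and smoothness includes the time $t=T$. The norm $\|f\|_k$ is the sum of the suprema over $\HH$ of all space-time derivatives of order at most $k$. We write $C_b^\infty$ for the functions with all these norms finite. If $\cG$ is relatively open in $\HH$, the support of a function in $C_c^\infty(\cG)$ may meet $\{t=T\}$.

Set $v_h=(v_1,v_2)$, $\nabla_h=(\partial_1,\partial_2)$ and $x^\perp=(-x_2,x_1,0)$. The operators $\dv_h$ and $\Delta_h$ are the horizontal divergence and Laplacian. Horizontal vectors and $2\times2$ matrices are extended by zeros. Write $a\odot b=a\otimes b+b\otimes a$. A \emph{stress} is a symmetric $3\times3$ matrix field $R$, and we set $\cD R=(\dv R)_h$. For a horizontal matrix $S$, a horizontal vector $b$ and a scalar $c$,
\begin{equation}\label{Dblock}
\cD(S+b\odot e_3+c\,e_3\otimes e_3)=\dv_hS+\partial_3b.
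\end{equation}
Define
$$\cN(v)=\partial_tv+v\cdot\nabla v-\nu\Delta v,\qquad
\cB(v,w)=v\odot w+w\otimes w-\nu(\nabla w+\nabla w^{\mathsf T}).$$
If $v$ and $w$ are divergence free, then
\begin{equation}\label{difference}
\cN(v+w)-\cN(v)=\partial_tw+\dv\cB(v,w).
\end{equation}

Let $z_*=(0,T)$, and let $d$ be the Euclidean distance to $z_*$ in space-time. Let $f$ be smooth in a punctured neighborhood of $z_*$ in $\HH$. We call $f$ \emph{tempered} if each of its derivatives is bounded near $z_*$ by $Cd^{-A}$ for some $A$, which may depend on the derivative. We call $f$ \emph{flat} if each derivative is bounded near $z_*$ by $C_Md^M$ for every $M$. A flat function extends smoothly to $z_*$. The product of a flat function and a tempered function is flat.

\subsection{The singular solutions}
After a translation in time, the construction of \cite{ON} gives the following.

\begin{theorem}[\cite{ON}]\label{quotedNS}
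For every $\nu>0$ there are $r>0$ and fields $U,P$ on $\cG\setminus\{z_*\}$, where $\cG=B_r(0)\times(T-r,T]$, such that:
\begin{enumerate}
\item[(i)] $U,P$ are smooth, $\dv U=0$, and $U$ is unbounded in every neighborhood of $z_*$;
\item[(ii)] the force $f=\cN(U)+\nabla P$ is flat;
\item[(iii)] $U$ is tempered.
\end{enumerate}
\end{theorem}

\begin{rem}
This records more than the statement of \cite[Theorem 1.1]{ON}. Properties (i) and (ii) are in \cite[Theorem 3.1 and Section 10]{ON}; for (i) see also \cite[Section 1]{CIV}. Property (iii) expresses the power bounds on the base flow and on the summed corrections in \cite[Sections 5 and 9]{ON}. The construction is also presented in \cite{LR}.

The estimates there are written in a similarity length $\varrho$, defined by $\varrho^2-\varrho^{2\delta}x_3^2=T-t$ with $\delta>0$ small. Where $|x_h|\le C\varrho$ we have $\varrho^2\lesssim d\lesssim\varrho^{1-\delta}$, so power bounds and flatness in $\varrho$ are the same as in $d$. In the remaining region the force vanishes and $U$ is an explicit rotating flow, whose derivatives are bounded by powers of $|x_h|$. In that region $d\lesssim|x_h|^{1-\delta}$.
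\end{rem}

\begin{theorem}[{\cite[Theorem 1.1]{OE}}]\label{quotedE}
There is a divergence-free $U_0\in C_c^\infty(\R^3)$ whose maximal Euler solution $U\in\bigcap_mC([0,T_*);H^m)$ satisfies $0<T_*<\infty$ and $\int_0^{T_*}\|\curl U\|_{L^\infty}dt=\infty$.
\end{theorem}

\subsection{Transformation of a force into a stress}
Let $F$ be a horizontal field with compact support in $x$. Its \emph{moments} are the integrals $\int F\cdot X\,dx$ with $X=e_1,e_2,x^\perp$. If $R$ and $q$ have compact support in $x$, the moments of $\cD R$ and $\nabla_hq$ vanish, since $\nabla X$ is antisymmetric. The converse is of a known type (compare \cite{IO}), and we include the proof.

\begin{lemma}\label{antidiv}
Let $\Omega\subset\R^3$ be open and connected, $K\subset\Omega$ compact, and $I\subset(-\infty,T]$ a compact interval. Let the scalar $g$ and the horizontal field $F$ be smooth on $\HH$ and supported in $K\times I$. Assume that $\int g\,dx$ and the moments of $F$ vanish for each $t$. Then $g=\dv G$ and $F=\cD R$, where the vector field $G$ and the stress $R$ are smooth and supported in $K'\times I$ for a compact set $K'\subset\Omega$.
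\end{lemma}
\begin{proof}
First let $\Omega$ be a cube. Choose a bump $\eta(x_3)$ of integral one in its vertical side, and let a bar denote the integral in $x_3$. Then $g-\eta\bar g$ is the $x_3$ derivative of a compactly supported function. Repeating this in $x_2$ and $x_1$ gives $g=\dv G$. The same argument works in the plane.

Likewise $F=\partial_3b+\eta\bar F$ and $\bar F_i=\sum_{j=1}^2\partial_jM_{ij}$, with $b,M$ compactly supported. Put $m=(M_{12}-M_{21})/2$. Since $2\int m=\int\bar F\cdot x^\perp=0$, we can write $m=\dv_hc$. The divergence of the antisymmetric part of $M$ is
$$\begin{pmatrix}\partial_2m\\-\partial_1m\end{pmatrix}
=\dv_h\begin{pmatrix}2\partial_2c_1&\partial_2c_2-\partial_1c_1\\ \partial_2c_2-\partial_1c_1&-2\partial_1c_2\end{pmatrix}.$$
So $\bar F=\dv_hS$ with $S$ symmetric, and we take $R=\eta S+b\odot e_3$.

In general, cover $K$ by finitely many open cubes in $\Omega$, ordered so that each cube after the first meets an earlier one. Split $F$ by a partition of unity. The fields $e_1,e_2,x^\perp$ are linearly independent on every open set. Hence we can transfer the moments of the last piece to an earlier piece, using a linear combination of three fixed test fields supported in the overlap. Continuing down to the first cube, we obtain pieces with zero moments, each supported in one cube. The same argument applies to $g$. All these operations are linear and act at fixed $t$.
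\end{proof}

\subsection{The Setup}
Let $v$ be a vector field, not necessarily divergence free. We say that $(w,q)$ \emph{changes $R$ to $R^+$ over $v$} if
\begin{equation}\label{change}
\dv w=0,\qquad \partial_tw_h+\cD\cB(v,w)+\nabla_hq+\cD R=\cD R^+ .
\end{equation}
If $R^+=0$, we say that $(w,q)$ \emph{removes} $R$. The same stress may be added to both $R$ and $R^+$. Moreover,
$$\cB(v,w_1+w_2)=\cB(v,w_1)+\cB(v+w_1,w_2).$$
Thus a change over $v$ by $(w_1,q_1)$, followed by a change over $v+w_1$ by $(w_2,q_2)$, is a change over $v$ by their sum.

By \eqref{difference}, if $\dv v=0$ and $(\cN(v)+\nabla p)_h=\cD R$, then a pair removing $R$ gives $(\cN(v+w)+\nabla(p+q))_h=0$. Our goal is therefore to prove:

\begin{theorem}\label{removal}
Let $\nu\ge0$, let $\cG$ be relatively open in $\HH$, and let $R\in C_c^\infty(\cG)$ be a stress.
\begin{enumerate}
\item[(a)] If $v$ is smooth on $\cG$, there is $(w,q)\in C_c^\infty(\cG)$ which removes $R$ over $v$.
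\item[(b)] Suppose that $z_*\in\cG$, that $v$ is smooth on $\cG\setminus\{z_*\}$ and tempered, and that $R$ is flat. Then there is a flat $(w,q)\in C_c^\infty(\cG)$ which removes $R$ over $v$ on $\cG\setminus\{z_*\}$.
\end{enumerate}
\end{theorem}

No smallness is assumed on $v$ or $R$.

\section{The Oscillatory Formulation}\label{waves}
Fix an integer $N\ge1$ and a number $L\ge2$. Amplitudes will vary on the scale $1/L$. The space and time frequencies are
\begin{equation}
\lambda=L^2,\qquad\mu=L^6,\qquad E_\xi(x,t)=\exp\big(i(\lambda\,\xi\cdot x+\mu\,\xi_3t)\big),\quad\xi\in\R^3 .
\end{equation}

Let $(n_a,s_a)$, $1\le a\le6$, list the pairs in which $s=\pm1$ and $n$ is the horizontal unit vector with angle $0$, $\pi/3$ or $2\pi/3$. Set $\zeta_a=n_a-s_ae_3$. The three matrices $n\otimes n$ form a basis of the symmetric $2\times2$ matrices, and their sum is $\frac32I_h$, where $I_h$ is the horizontal identity. Since
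$$\zeta_a\otimes\zeta_a=n_a\otimes n_a-s_a\,n_a\odot e_3+e_3\otimes e_3,$$
there are linear forms $\gamma_a$ such that, for every symmetric $S$,
\begin{equation}\label{span}
S-\sum_a\gamma_a(S)\,\zeta_a\otimes\zeta_a\in\R\,e_3\otimes e_3,\qquad
\sum_a\zeta_a\otimes\zeta_a=3I_h+6\,e_3\otimes e_3 .
\end{equation}

Choose once and for all numbers $M_{j,a}\in[1,2]$, for $j\ge1$ and $1\le a\le6$, which are linearly independent over $\mathbb Q$. Put
$$\xi_{j,a}=M_{j,a}(n_a+s_ae_3).$$
Let $\Gamma_j$ be the additive group generated by the $\xi_{l,a}$ with $l\le j$, and let $\Gamma_0=\{0\}$. A nontrivial integer combination of the generators has nonzero third component. Hence the generators are independent over $\mathbb Z$, and
\begin{equation}\label{nonres}
\xi\in\Gamma_j\setminus\{0\}\quad\Longrightarrow\quad\xi_3\ne0 .
\end{equation}

A \emph{wave sum} is a finite expression $f=\sum_{\xi\in\Gamma_N}f_\xi E_\xi$ with $f_\xi\in C_b^\infty$ and $f_{-\xi}=\overline{f_\xi}$. The coefficients are part of the data. Those of products and derivatives are computed in the obvious way, and supports are understood coefficient by coefficient. The \emph{mean} of $f$ is $\langle f\rangle=f_0$. We call $f$ \emph{slow} if it has no other coefficient.

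We write $f=O(s)$ if the frequencies of $f$ lie in a finite set depending only on $N$, and
\begin{equation}\label{order}
\|f_\xi\|_k\le C\,s\,L^k\qquad\text{for all }k\ge0,
\end{equation}
with $C$ depending only on $k,N,\nu$. In the next two lemmas, the constants and frequency sets in the conclusion depend on those in the hypothesis. These lemmas will be applied a number of times depending only on $N$. As only finitely many frequencies occur, $|\xi|$ and $1/|\xi_3|$ for $\xi\neq0$ count as constants.

If $f=O(s)$ and $g=O(s')$, then
\begin{equation}\label{rules}
fg=O(ss'),\qquad\nabla f=O(\lambda s),\qquad\partial_tf=O(\mu s),\qquad\|f\|_k\le CsL^{6k}.
\end{equation}
A derivative which falls only on a coefficient costs a factor $L$.

\section{Estimates of the stress}
We treat the oscillatory part and the mean of a stress separately. Then we estimate the remainder and iterate.

\subsection{Estimates of the oscillatory term}
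\begin{lemma}\label{osc}
There are linear operators $\cY,\cT$ on stresses which are wave sums of mean zero, with the following properties. They act on each frequency separately and do not enlarge supports. The field $\cY Z$ is divergence free, $\cT Z$ is a stress, and
\begin{equation}\label{osc1}
\partial_t(\cY Z)_h+\cD Z=\cD\,\cT Z .
\end{equation}
If $Z=O(s)$, then $\cY Z=O(sL^{-4})$ and $\cT Z=O(sL^{-1})$.
\end{lemma}
\begin{proof}
Write a single term as $Z_\xi E_\xi=S+b\odot e_3+c\,e_3\otimes e_3$, with $S$ and $b$ horizontal. By \eqref{nonres} we may define
$$A=-\frac1{i\mu\xi_3}\Big(b+\frac{\dv_hS}{i\lambda\xi_3}\Big),\qquad y=(\partial_3A,\,-\dv_hA).$$
Then $\dv y=0$, and \eqref{Dblock} gives
$$\partial_ty_h+\cD(Z_\xi E_\xi)=\dv_h\Big(S-\frac{\partial_3S}{i\lambda\xi_3}\Big)+\partial_3\big(\partial_tA-i\mu\xi_3A\big).$$
Let $\cY Z$ be the sum over $\xi$ of the fields $y$. Let $\cT Z$ be the sum of the stresses
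$$\Big(S-\frac{\partial_3S}{i\lambda\xi_3}\Big)+\big(\partial_tA-i\mu\xi_3A\big)\odot e_3 .$$
Opposite frequencies give conjugate terms, and \eqref{osc1} holds.

We have $A=O(s/\mu)$, so $y=O(s\lambda/\mu)=O(sL^{-4})$. In each of the last two brackets, the derivative of $E_\xi$ cancels. They are therefore $O(sL/\lambda)$ and $O(sL/\mu)$, and both are $O(s/L)$.
\end{proof}

Thus $(\cY Z,0)$ changes $Z$ to $\cT Z+\cB(V,\cY Z)$ over any $V$.

\subsection{Estimates of the mean term}
A mean stress of size $\sigma^2$ requires waves of size $\sigma$. Their linear errors are much larger than $\sigma^2$. The point of the next lemma is that these errors never contribute to the mean.

\begin{lemma}\label{mean}
Let $1\le j\le N$ and $0<\sigma\le1$. Let $V=O(L)$ be a vector field with frequencies in $\Gamma_{j-1}$, and let $S=O(\sigma^2)$ be a slow stress. Then there are wave sums with frequencies in $\Gamma_j$,
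$$w=O(\sigma),\qquad q=O(\sigma L^4),\qquad Z=O(L^{-N}),$$
and a slow stress $S^+=O(\sigma^2/L)$, such that $(w,q)$ changes $S$ to $S^++Z$ over $V$. All of them are supported within distance $1/(NL)$ of $\supp S$.
\end{lemma}
\begin{proof}
Write $\xi_a=\xi_{j,a}$ and $M_a=M_{j,a}$. Call $\xi\in\Gamma_j$ odd or even according to the parity of the sum of its six coordinates along $\xi_1,\dots,\xi_6$. Every element of $\Gamma_{j-1}$ is even. We write $f=O_*(s)$ if the odd part of $f$ is $O(s\sigma)$ and the even part is $O(s\sigma^2)$. Since $\sigma\le1$ and $V$ has only even frequencies,
\begin{equation}\label{parity}
O_*(s)\,O_*(s')=O_*(ss'),\qquad V\,O_*(s)=O_*(Ls),\qquad\langle O_*(s)\rangle=O(s\sigma^2).
\end{equation}
Derivatives and the operators $\cY,\cT$ preserve frequencies. So they act on $O_*$ with the same factors as on $O$.

\textbf{Step 1: the main waves.}
Choose a slow cutoff $\chi=O(1)$, equal to one on $\supp S$ and supported within distance $1/(NL)$ of that set. It is obtained by mollifying an indicator function. Choose a constant $K\geq1$ with $|\gamma_a(S)|\le K\sigma^2$ for all $a$. Set
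$$A_a=\chi\Big(K\sigma^2-\tfrac12\gamma_a(S)\Big)^{1/2}.$$
The expression in brackets is at least $K\sigma^2/2$, so the chain rule gives $A_a=O(\sigma)$. By \eqref{span} and \eqref{Dblock},
\begin{equation}\label{cancel}
\cD\Big(S+2\sum_aA_a^2\,\zeta_a\otimes\zeta_a\Big)=\nabla_h(6K\sigma^2\chi^2).
\end{equation}
Define
$$\phi=-\sum_a\frac{s_aA_a}{(\lambda M_a)^2}(E_{\xi_a}+E_{-\xi_a}),\qquad
w_0=(\nabla_h\partial_3\phi,\,-\Delta_h\phi),\qquad q=-\partial_t\partial_3\phi-6K\sigma^2\chi^2 .$$
Then $\dv w_0=0$ and $q=O(\sigma\mu/\lambda)=O(\sigma L^4)$. The field $w_0$ has only the odd frequencies $\pm\xi_a$, and
$$w_0=\sum_aA_a\zeta_a(E_{\xi_a}+E_{-\xi_a})+O(\sigma/L).$$
In particular $w_0=O_*(1)$. Since $\partial_t(w_0)_h=\nabla_h\partial_t\partial_3\phi$, identity \eqref{cancel} shows that $(w_0,q)$ changes $S$ over $V$ to
$$\cB(V,w_0)-2\sum_aA_a^2\,\zeta_a\otimes\zeta_a=S_0+Z_0,$$
where $S_0$ is the mean and $Z_0$ has mean zero. The terms of $\cB(V,w_0)$ which are linear in $w_0$ are odd. Therefore
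$$S_0=\langle w_0\otimes w_0\rangle-2\sum_aA_a^2\,\zeta_a\otimes\zeta_a=O(\sigma^2/L).$$
By \eqref{rules} and \eqref{parity}, $Z_0=O_*(L^2)$.

\textbf{Step 2: the correctors.}
Put $V_0=V+w_0$. Suppose that $V_l-V=O_*(1)$, and that $Z_l=O_*(L^{2-l})$ has mean zero. Set
$$y_l=\cY Z_l=O_*(L^{-2-l}),\qquad V_{l+1}=V_l+y_l .$$
The pair $(y_l,0)$ changes $Z_l$ over $V_l$ to
$$\Big[\cT Z_l-\nu(\nabla y_l+\nabla y_l^{\mathsf T})\Big]+\Big[V_l\odot y_l+y_l\otimes y_l\Big].$$
The first bracket has mean zero and is $O_*(L^{1-l})$. By \eqref{parity}, the second is $O_*(L^{-1-l})$. So the sum equals $S_{l+1}+Z_{l+1}$, with
$$S_{l+1}=O(\sigma^2L^{-1-l})\ \text{ slow},\qquad Z_{l+1}=O_*(L^{1-l})\ \text{ of mean zero}.$$
This closes the induction.

We stop at $Z=Z_{N+2}=O_*(L^{-N})$ and take
$$w=w_0+\sum_{l=0}^{N+1}y_l,\qquad S^+=\sum_{l=0}^{N+2}S_l .$$
The stated bounds follow, and every term is supported in $\supp\chi$.
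\end{proof}

\subsection{Estimates of the remainder term}
We now pass from wave sums to general smooth data. Put
$$m_k(v,R)=1+\|v\|_k+\|R\|_k .$$

\begin{prop}\label{stage}
Let $N\ge1$ and $L\ge2$. Let $v,R\in C_b^\infty$ satisfy $\|v\|_0\le L$ and $\|R\|_0\le1$. There are $w,q,R^+\in C_b^\infty$, supported within distance $2/L$ of $\supp R$, such that $(w,q)$ changes $R$ to $R^+$ over $v$. For every $k\ge0$ they satisfy
\begin{align}
\|w\|_k+\|q\|_k&\le C\|R\|_0^{1/2}L^{6k+4},\label{st1}\\
\|R^+\|_0&\le CL^{-N}m_N(v,R),\label{st2}\\
m_k(v+w,R^+)&\le CL^{6k}m_k(v,R),\label{st3}
\end{align}
where $C$ depends only on $k,N,\nu$.
\end{prop}
\begin{proof}
We may assume $\varepsilon=\|R\|_0>0$. Choose a smooth kernel $\psi$ supported in $\{|(x,t)|<1,\ t>0\}$, of integral one, whose integrals against the monomials of degrees $1,\dots,N$ vanish. A suitable polynomial times a bump function has these properties. Put $\tilde f(z)=\int f(z-z'/L)\psi(z')\,dz'$. This uses only earlier times, so it is defined on $\HH$, and
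$$\|\tilde f\|_k\le CL^k\|f\|_0,\qquad\|\tilde f\|_k\le C\|f\|_k,\qquad\|f-\tilde f\|_0\le CL^{-N}\|f\|_N .$$
As slow wave sums, $\tilde v=O(L)$ and $\tilde R=O(\varepsilon)$.

Starting from $\tilde v$ and $\tilde R$, apply Lemma \ref{mean} for $j=1,\dots,N$, with $\sigma^2=\varepsilon L^{1-j}$. After each application, add the new velocity to $V$, take $S^+$ as the next slow stress, and leave the term $Z$ untouched. The hypotheses are preserved. We obtain
$$w=O(\varepsilon^{1/2}),\qquad q=O(\varepsilon^{1/2}L^4),$$
which change $\tilde R$ over $\tilde v$ to a stress $\hat Z=O(L^{-N})$. Their supports lie within distance $1/L$ of $\supp\tilde R$.

Over $v$, the same pair changes $R$ to
$$R^+=\hat Z+(R-\tilde R)+(v-\tilde v)\odot w .$$
The three estimates follow from \eqref{rules} and the bounds for the mollifier.
\end{proof}

The powers of $L$ in \eqref{st1} and \eqref{st3} do not depend on $N$. This allows us to remove the stress completely.

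\begin{prop}\label{exact}
For $k\ge0$ put $N_0=600(k+1)$. There is $C=C(k,\nu)$ with the following property. If $v,R\in C_b^\infty$, $\|R\|_0\le1$ and $L\ge Cm_{N_0}(v,R)$, then there is $(w,q)\in C_b^\infty$ which removes $R$ over $v$, is supported within distance $3/L$ of $\supp R$, and satisfies
\begin{equation}\label{exactest}
\|w\|_k+\|q\|_k\le C\|R\|_0^{1/2}L^{6k+4}+L^{-1}.
\end{equation}
\end{prop}
\begin{proof}
Let $C_N\ge2$ be a nondecreasing sequence which bounds the constants of Proposition \ref{stage} when both of its indices are at most $N$. Take $C=C_{N_0}$. Write $m_N=m_N(v,R)$ and $L_n=L^{25^n}$. The inequality $C_N^{n+1}m_N\le L_n$ holds for all $n\ge0$ if $N=N_0$. For any fixed $N$ it holds when $n$ is large. So we can choose integers $N_0\le N_1\le\cdots$, tending to infinity, with
\begin{equation}\label{slowN}
C_{N_n}^{\,n+1}m_{N_n}\le L_n\qquad(n\ge0).
\end{equation}

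Set $(v_0,R_0)=(v,R)$. Apply Proposition \ref{stage} to $(v_n,R_n)$ with parameters $N_n,L_n$. Call the result $(w_n,q_n,R_{n+1})$, and put $v_{n+1}=v_n+w_n$. We check by induction that this is allowed. Since $\prod_{l<n}L_l\le L_n^{1/24}$, the earlier applications of \eqref{st3} give
$$m_N(v_n,R_n)\le C_{N_n}^{\,n}m_NL_n^{N/4}\qquad(0\le N\le N_n).$$
With $N=0$, this and \eqref{slowN} give $\|v_n\|_0\le L_n$. With $N=N_n$, estimate \eqref{st2} gives
$$\|R_{n+1}\|_0\le L_n^{1-3N_n/4}\le L_n^{-N_n/2}=L_{n+1}^{-N_n/50}\le1 .$$
So the induction continues.

For $n\ge1$ and $l\le N_n$, estimate \eqref{st1} now yields
$$\|w_n\|_l+\|q_n\|_l\le L_n^{6l+5-N_{n-1}/100}.$$
Since $N_n\to\infty$, the series $w=\sum w_n$ and $q=\sum q_n$ converge in every norm $\|\cdot\|_l$. For $l=k$ the right side is at most $L_n^{-1}$, and $\sum_{n\ge1}L_n^{-1}\le L^{-1}$. Adding \eqref{st1} for $n=0$ proves \eqref{exactest}.

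The supports grow by at most $\sum_n2/L_n\le3/L$. Finally $R_n\to0$ uniformly, so $\cD R_n\to0$ as distributions. Hence \eqref{change} holds in the limit with $R^+=0$.
\end{proof}

\section{Proof of main theorem}
We first prove Theorem \ref{removal}. We then use it to transfer the singularity to the Boussinesq system.

\begin{proof}[\textbf{Proof of Theorem \ref{removal}}]
(a) Equation \eqref{change} involves $v$ only on $\supp w$. Multiplying $v$ by a cutoff equal to one near $\supp R$, we may assume $v\in C_b^\infty$. Choose an integer $M\ge\max(1,\|R\|_0)$. Apply Proposition \ref{exact} to $R/M$, and repeat this $M$ times, each time over the updated velocity. If $L$ is large each time, the supports stay in the prescribed neighborhood of $\supp R$.

(b) Take a smooth function $\psi$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. Set
$$R_j=\big(\psi(2^jd)-\psi(2^{j+1}d)\big)R,\qquad \Sigma_j=\{\tfrac13\,2^{-j}\le d\le\tfrac52\,2^{-j}\}.$$
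The shell $\Sigma_j$ contains the $2^{-j}/6$ neighborhood of $\supp R_j$. The shells $\Sigma_j$ and $\Sigma_{j'}$ are disjoint if $|j-j'|\ge3$. Since $R$ is flat,
\begin{equation}\label{flatR}
\|R_j\|_k\le C_{k,M}2^{-jM}\qquad\text{for all }k,M.
\end{equation}
Fix $j_0$ so large that $\{d\le2^{2-j_0}\}\subset\cG$ and $\|R_j\|_0\le1$ for $j\ge j_0$. The stress $R-\sum_{j\ge j_0}R_j$ is supported away from $z_*$. We remove it by (a), applied in $\cG\setminus\{z_*\}$. The updated velocity is still tempered.

Now consider the indices $j\ge j_0$ in one residue class modulo $3$, and call the current velocity $v$. Let $v_j$ be $v$ times a cutoff at scale $2^{-j}$, equal to one on $\Sigma_j$ and supported in $\{2^{-j-2}\le d\le2^{2-j}\}$. Each norm $\|v_j\|_N$ is bounded by a constant times a power of $2^j$.

Fix $k$. Choose $A>k+1$ so large that $L=2^{jA}$ satisfies the hypothesis of Proposition \ref{exact} for $(v_j,R_j)$, for all large $j$. By \eqref{exactest} and \eqref{flatR}, for all large $j$ there is a pair $(w_j,q_j)$ which removes $R_j$ over $v$ and satisfies
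$$\supp(w_j,q_j)\subset\Sigma_j,\qquad\|w_j\|_k+\|q_j\|_k\le2^{-jk}.$$
This holds for every $k$. So we can choose the pairs to satisfy it with $k=k_j$, where $k_j\to\infty$. For finitely many initial $j$ we use (a) instead, with support in $\Sigma_j$.

The pairs have disjoint supports. Their sum therefore removes the sum of the corresponding $R_j$. It is flat, because $d$ is comparable to $2^{-j}$ on $\Sigma_j$. Hence the updated velocity is again tempered, and we can treat the other two residue classes in turn.
\end{proof}

\begin{theorem}\label{transfer}
Let $\nu,\kappa\ge0$ and $\cG=B_r(0)\times(T-r,T]$. Let $U,P$ be smooth on $\cG\setminus\{z_*\}$, with $\dv U=0$, $U$ tempered, and $f=\cN(U)+\nabla P$ flat. Let $(\bar u,\bar p,\bar\theta)$ be a smooth solution of \eqref{eq} on $\cG$ with source $\bar Q$.

Then there are $Q\in C_c^\infty(\cG)$ and a smooth solution $(u,p,\theta)$ of \eqref{eq} on $\cG\setminus\{z_*\}$ with source $\bar Q+Q$. It agrees with $(\bar u,\bar p,\bar\theta)$ outside a compact subset of $\cG$, and $u-U$ and $\theta$ are flat.
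\end{theorem}
\begin{proof}
\textbf{Step 1: gluing.}
Choose $\chi_1\in C_c^\infty(B_r)$ equal to one on $B_{r/2}$. Choose a smooth $\chi_2(t)$ equal to zero for $t\le T-r/2$ and to one for $t\ge T-r/4$. The function
$$g=\chi_2\nabla\chi_1\cdot(U-\bar u)=\dv\big(\chi_1\chi_2(U-\bar u)\big)$$
is smooth up to $t=T$, is supported away from $x=0$, and has integral zero in $x$. Lemma \ref{antidiv}, with $\Omega=B_r\setminus\{0\}$, gives $g=\dv G$. Set
$$W_0=\chi_1\chi_2(U-\bar u)-G,\qquad P_0=\bar p+\chi_1\chi_2(P-\bar p).$$
Then $\dv W_0=0$, and $(\bar u+W_0,P_0)=(U,P)$ near $z_*$.

For a divergence-free $W$ with compact support in $B_r$, define
$$F[W]=\big(\cN(\bar u+W)+\nabla P_0\big)_h=\partial_tW_h+\cD\cB(\bar u,W)+\nabla_h(P_0-\bar p).$$
Here we used \eqref{difference} and the fact that $(\cN(\bar u)+\nabla\bar p)_h=0$. For $t<T$ and $X=e_1,e_2,x^\perp$, we get
\begin{equation}\label{moments}
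\int F[W]\cdot X\,dx=\frac d{dt}\int W\cdot X\,dx .
\end{equation}
For $X=e_1,e_2$ the right side vanishes, since $W_i=\dv(x_iW)$.

Near $z_*$ we have $F[W_0]=f_h$, so $F[W_0]$ is smooth on all of $\cG$. By \eqref{moments}, the function $J(t)=\int W_0\cdot x^\perp dx$ is smooth up to $t=T$. It vanishes for $t\le T-r/2$. Choose a radial function $\beta\in C_c^\infty(B_r\setminus\{0\})$ with $\int\beta|x^\perp|^2dx=1$. The field $\beta x^\perp$ is divergence free. Put
$$W=W_0-J(t)\,\beta\,x^\perp,\qquad V=\bar u+W,\qquad F=F[W].$$
Then $F\in C_c^\infty(\cG)$, $F=f_h$ near $z_*$, and all moments of $F$ vanish. The field $V$ equals $U$ near $z_*$, so it is tempered.

\textbf{Step 2: a flat stress.}
Set
$$b(x,t)=\int_0^{x_3}F(x_1,x_2,s,t)\,ds,\qquad R_1=\chi_1\,b\odot e_3 .$$
The points on the segment of integration are no farther from $z_*$ than $(x,t)$ is. Hence $R_1$ is flat. By \eqref{Dblock}, the field $F-\cD R_1$ vanishes for $|x|<r/2$. Its moments are zero. Lemma \ref{antidiv} gives $F-\cD R_1=\cD R_2$, with $R_2$ supported away from $x=0$. Thus $R=R_1+R_2\in C_c^\infty(\cG)$ is flat, and
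$$(\cN(V)+\nabla P_0)_h=\cD R .$$

\textbf{Step 3: the temperature and the source.}
Let $(w,q)$ be given by Theorem \ref{removal}(b), applied over $V$. Set
$$u=V+w,\qquad p=P_0+q,\qquad\theta=(\cN(u)+\nabla p)_3,$$
$$Q=\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta-\bar Q .$$
We have $(\cN(u)+\nabla p)_h=0$, so \eqref{eq} holds with source $\bar Q+Q$. Outside a compact subset of $\cG$ we have $(u,p)=(\bar u,\bar p)$, and therefore $\theta=\bar\theta$ and $Q=0$.

Near $z_*$ we have $u-U=w$ and
$$\theta=f_3+\big(\partial_tw+\dv\cB(U,w)+\nabla q\big)_3 .$$
Since $f,w,q$ are flat and $U$ is tempered, $\theta$ is flat. Since $u$ is tempered, $\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta$ is flat as well. Hence $Q\in C_c^\infty(\cG)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{main} and \ref{general} and of Corollary \ref{onedir}}]
Translate $x_0$ to the origin, and decrease $r$ so that Theorem \ref{quotedNS} applies. Apply Theorem \ref{transfer}, and extend the solution by $(\bar u,\bar p,\bar\theta)$ outside $\cG$. Since $u-U$ is flat, $u$ is unbounded near $z_*$. By Borel's lemma and a cutoff, $Q$ extends past $t=T$ to an element of $C_c^\infty(B_r\times(T-r,T+r))$. This proves Theorem \ref{general}.

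For Theorem \ref{main}, take the zero solution as the background. Then $\theta$ is bounded in $L^2$, and the identity
$$\frac12\frac d{dt}\|u\|_{L^2}^2+\nu\|\nabla u\|_{L^2}^2=\int\theta u_3\,dx$$
gives the energy bounds. On $[0,T']$ with $T'<T$, both $\nabla u$ and $\nabla\theta$ are bounded. The $L^2$ estimate for the difference of two solutions and Gronwall's inequality then give uniqueness.

For Corollary \ref{onedir}, extend $\theta$ past $T$ to a function $g\in C_c^\infty(\R^3\times(0,\infty))$, and rotate $e_3$ to $e$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{inviscid}}]
Let $U$ be the solution of Theorem \ref{quotedE}, with pressure $P$ and vorticity $\omega$. The Euler equations are invariant under rotations. So we may assume that the vector $\int x\times U_0\,dx$ is horizontal. Also $\int U_0\,dx=0$, because $U_0$ is divergence free with compact support.

Fix $t_1\in(0,T_*)$. Choose a smooth $\chi(t)$ equal to zero for $t\le t_1/4$ and to one for $t\ge3t_1/4$. Put $V=\chi U$ and
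$$F_0=\cN(V)+\nabla(\chi P)=\dot\chi\,U+(\chi^2-\chi)\,U\cdot\nabla U .$$
Then $\curl F_0=\dot\chi\,\omega+(\chi-\chi^2)\partial_t\omega$. For $t\le t_1$ the vorticity is supported in a fixed ball. Outside this ball $F_0=\nabla\pi$, where we normalize $\pi$ to vanish at a fixed point. Take a cutoff $\eta(x)$ equal to zero near the ball and to one far away. Then $F=F_0-\nabla(\eta\pi)$ belongs to $C_c^\infty(\R^3\times(0,t_1))$, and $\curl F=\curl F_0$.

Every compactly supported field $G$ satisfies
$$\int G\,dx=\frac12\int x\times\curl G\,dx,\qquad\int x\times G\,dx=-\frac12\int|x|^2\curl G\,dx .$$
The linear and angular impulses $\frac12\int x\times\omega\,dx$ and $-\frac12\int|x|^2\omega\,dx$ are conserved by the Euler flow \cite[Section 1.7]{MB}. It follows that
$$\int F\,dx=\dot\chi\int U_0\,dx=0,\qquad\int F\cdot x^\perp dx=\dot\chi\;e_3\cdot\!\int x\times U_0\,dx=0 .$$
By Lemma \ref{antidiv}, $F_h=\cD R$ with $R\in C_c^\infty(\R^3\times(0,t_1))$. Theorem \ref{removal}(a), with $T=t_1$, gives $(w,q)\in C_c^\infty(\R^3\times(0,t_1))$ which removes $R$ over $V$. Set
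$$u=V+w,\qquad p=\chi P-\eta\pi+q,\qquad\theta=F_3+\big(\partial_tw+\dv\cB(V,w)+\nabla q\big)_3 .$$
Then $\cN(u)+\nabla p=\theta e_3$. Both $\theta$ and $Q=\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta$ belong to $C_c^\infty(\R^3\times(0,t_1))$. The solution vanishes near $t=0$ and equals $(U,P,0)$ for $t\ge t_1$. Hence it blows up at $T_*$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L. Alp\"oge, T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, preprint, 2026.
\bibitem{CCN} S. Cao, Z. Chi, P. Nie, Density of forces producing Navier--Stokes blowup, arXiv:2609.10262.
\bibitem{Chae} D. Chae, Global regularity for the 2D Boussinesq equations with partial viscosity terms, Adv. Math. 203 (2006).
\bibitem{Chen} J. Chen, Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity II, arXiv:2605.15130.
\bibitem{CIV} P. Constantin, M. Ignatova, V. Vicol, Regularity of asymptotically axisymmetric solutions to the 3D Navier--Stokes equations with analytic forcing, arXiv:2609.20803.
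\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
\bibitem{CL} J.-M. Coron, P. Lissy, Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components, Invent. Math. 198 (2014).
\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, Invent. Math. 193 (2013).
\bibitem{Elgindi} T. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, Ann. of Math. 194 (2021).
\bibitem{EGM} T. Elgindi, T.-E. Ghoul, N. Masmoudi, On the stability of self-similar blow-up for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, Camb. J. Math. 9 (2021).
\bibitem{GZZ} C. Gao, L. Zhang, X. Zhang, Existence of blowup solutions to Boussinesq equations on $\R^3$ with dissipative temperature, arXiv preprint, July 2022.
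\bibitem{HR} T. Hmidi, F. Rousset, Global well-posedness for the Euler--Boussinesq system with axisymmetric data, J. Funct. Anal. 260 (2011).
\bibitem{IO} P. Isett, S.-J. Oh, On nonperiodic Euler flows with H\"older regularity, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{Kallen} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, Ark. Mat. 16 (1978).
\bibitem{LR} Z. Lei, X. Ren, Finite-time blowup for Navier--Stokes with smooth forcing, Parts I and II, arXiv:2609.35406 and arXiv:2611.06869.
\bibitem{MB} A. Majda, A. Bertozzi, Vorticity and Incompressible Flow, Cambridge University Press, 2002.
\bibitem{Nash1} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).
\bibitem{Nash2} J. Nash, The imbedding problem for Riemannian manifolds, Ann. of Math. 63 (1956).
\bibitem{NR} V. Nersesyan, M. Rissel, Global controllability of Boussinesq flows by using only a temperature control, arXiv:2404.09903.
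\bibitem{ON} OpenAI, Finite time blowup for Navier--Stokes, preprint, September 2026.
\bibitem{OE} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.
\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang, Z. Zhang, Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity, arXiv:2605.19716.
\bibitem{Shkoller} S. Shkoller, Incompressible Euler blowup below the $C^{1,\frac13}$ threshold, arXiv:2603.10945.
\bibitem{Zheng} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.
\end{thebibliography}

\end{document}
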